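\documentclass[a4paper,10pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm,a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\newcommand{\ve}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\lmax}{\lambda_{\max}}

\title{Benamou-Brenier flows and directed Poincar\'e inequalities for Ising measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We adapt the discrete Benamou-Brenier equation, introduced by Hillion for curves of measures on a graph, to stationary flows on the discrete cube. We deduce a directed Poincar\'e inequality for every Ising measure whose couplings satisfy $\lmax(\tanh J)<1$, whatever the external field. This answers a question of Ding and Mossel on monotonicity testing, with a threshold that cannot be raised. \\
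The same flows give a Brascamp-Lieb inequality on the cube. In particular, for couplings of arbitrary signs, the spectral gap of the Glauber dynamics is at least $1-\lmax(\tanh J)$.
\end{abstract}

\section{Introduction}

Let $\mu$ be a positive probability measure on the cube $\Omega:=\{-1,1\}^n$. We write $x\rightarrow y$ when $y$ is obtained from $x$ by changing one coordinate from $-1$ to $1$. The failure of a set $S\subset\Omega$ to be increasing can be measured locally or globally, by
\begin{equation}
\delta(S):=\frac1n\sum_{x\rightarrow y,\ x\in S,\ y\notin S}\mu(x) \ , \qquad \ve(S):=\min_{A \text{ increasing}}\mu(S\triangle A).
\end{equation}
The number $\delta(S)$ is the rejection probability of the \emph{edge test}: draw $x$ from $\mu$, set a uniformly chosen coordinate to $1$, and reject if this move exits $S$.

\medskip

For the uniform measure, Goldreich, Goldwasser, Lehman, Ron and Samorodnitsky proved in~\cite{GGLRS} that $\delta(S)\geq\ve(S)/n$. This was the first directed isoperimetric inequality. It has since been sharpened in~\cite{KMS}, extended to grids in~\cite{BCS}, and given an $L^2$ form in~\cite{FerreiraPinto} and~\cite{FeiFerreiraPinto}. All these results concern product measures. For arbitrary measures nothing similar is possible, since testing monotonicity then requires exponentially many queries, see~\cite{HalevyKushilevitz}. Undirected isoperimetric inequalities beyond product measures have recently been studied in~\cite{ChenChenZhang}.

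\medskip

The basic examples of interacting measures are the Ising measures
\begin{equation}\label{eq:Ising}
\mu(x)=\frac1Z\exp\Big(\sum_{i<j}J_{ij}x_ix_j+\sum_i B_ix_i\Big),
\end{equation}
which are called ferromagnetic when all the $J_{ij}$ are non-negative. Ding and Mossel ended their paper~\cite{DingMossel} with two questions. The first one, on censored random walks, has been solved in~\cite{ChenPeres}. The second one (\cite[Question 1.2]{DingMossel}) asks under which assumptions a ferromagnetic Ising measure satisfies
\begin{equation}\label{eq:DM}
\forall S\subset\Omega \ , \ \delta(S)\geq\left(\frac{\ve(S)}{n}\right)^a
\end{equation}
for a fixed constant $a$. They observed that~\eqref{eq:DM} fails for the Curie-Weiss model at low temperature. We know of no positive result at any fixed non-trivial temperature.

\medskip

In this paper we give such an assumption, and show that its threshold is optimal. It makes sense for any positive measure. For $i\neq j$, let $x^{\pm\pm}$ be the four points obtained from $x$ by prescribing the coordinates $i$ and $j$. We set
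\begin{equation}\label{eq:defT}
J_{ij}(x):=\frac14\log\frac{\mu(x^{++})\mu(x^{--})}{\mu(x^{+-})\mu(x^{-+})} \ , \qquad T_{ij}(x):=\tanh J_{ij}(x),
\end{equation}
and $J_{ii}(x)=T_{ii}(x):=0$. For the measure~\eqref{eq:Ising} we have $J_{ij}(x)=J_{ij}$, and we write $T=\tanh J$. We will use the two numbers
\begin{equation}
\kappa:=\max_{x\in\Omega}\ \max_{|v|=1}\ \langle v,T(x)v\rangle \ , \qquad \kappa_+:=\max_{x\in\Omega}\ \max_{|v|=1,\ v\geq0}\ \langle v,T(x)v\rangle .
\end{equation}
They satisfy $0\leq\kappa_+\leq\kappa$, and they are equal for ferromagnets. The Dirichlet form of the Glauber dynamics, with each site updated at rate $1$, and its directed part are
\begin{equation*}
\cE(f):=\sum_{x\rightarrow y}c(x,y)(f(x)-f(y))^2 \ , \qquad \cE^-(f):=\sum_{x\rightarrow y}c(x,y)(f(x)-f(y))_+^2,
\end{equation*}
where $1/c(x,y):=1/\mu(x)+1/\mu(y)$. Finally, $\dist(f)$ denotes the distance in $L^2(\mu)$ from $f$ to the cone of increasing (that is, non-decreasing) functions.

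\begin{thm}\label{th:Directed}
For every positive measure $\mu$, every $f:\Omega\rightarrow\mathbb{R}$ and every $S\subset\Omega$, we have
\begin{equation}\label{eq:Directed}
\cE^-(f)\geq(1-\kappa_+)\dist(f)^2 \ , \qquad \delta(S)\geq\frac{1-\kappa_+}{2n}\,\ve(S).
\end{equation}
\end{thm}

For the uniform measure, the first inequality is the theorem of Fei and Ferreira Pinto~\cite{FeiFerreiraPinto}, which is the closest earlier result. Our answer to the question of Ding and Mossel is the following:

\begin{thm}\label{th:DM}
Let $\mu$ be a ferromagnetic Ising measure with an arbitrary field, so that $\kappa=\lmax(\tanh J)$.
\begin{enumerate}
\item If $\kappa<1$, then $\delta(S)\geq(1-\kappa)\ve(S)/(2n)$ for every $S$.
\item If $\kappa\leq1$ and $J_{ij}\leq K$ for all $i,j$, then~\eqref{eq:DM} holds with $a=3+3\cosh^2K$.
\item Consider a sequence of $d$-regular graphs on $n\rightarrow\infty$ vertices, with $d=d(n)$, whose adjacency matrices $W$ have second largest eigenvalue at most $o(d)$. Let $J=(b/d)W$ for a fixed $b\geq 0$, with zero field. Then~\eqref{eq:DM} holds with an exponent independent of $n$ if and only if $b\leq1$.
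\end{enumerate}
\end{thm}

The third point covers the Curie-Weiss model at all temperatures, the critical one included. In this model $\kappa\rightarrow b$, so the threshold $1$ cannot be replaced by any larger number. The condition $\kappa\leq 1$ is not necessary for each individual model, and a narrow range of temperatures remains undecided on graphs of fixed degree. We state it in Remark~\ref{rk:open}.

\medskip

The proof also gives an undirected inequality, which is a discrete counterpart of that of Brascamp and Lieb~\cite{BrascampLieb}. Let $P_if$ be the conditional expectation of $f$ given the coordinates other than $i$, and let $Df(x)$ be the vector with components $D_if(x):=x_i(f(x)-P_if(x))$.

\begin{thm}\label{th:BL}
If $\kappa<1$, then every $f:\Omega\rightarrow\mathbb{R}$ satisfies
\begin{equation}\label{eq:BL}
\Var_\mu(f)\leq\sum_{x\in\Omega}\mu(x)\,\big\langle Df(x),(I-T(x))^{-1}Df(x)\big\rangle\leq\frac{\cE(f)}{1-\kappa}.
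\end{equation}
\end{thm}

Two field-independent criteria for a spectral gap are classical. The Dobrushin-type condition of~\cite{Hayes} and~\cite{Wu} asks that $\lmax(\tanh|J|)<1$, and so ignores the signs. The condition of~\cite{BauerschmidtBodineau} and~\cite{EKZ} asks that $\lmax(J)-\lambda_{\min}(J)<1$. Each of them implies $\kappa<1$, see Paragraph~\ref{sec:Signs}. For general measures, a spectral gap was obtained in~\cite{AJKPV} when the norms $\|J(x)\|$ are below a small absolute constant.

\medskip

Our starting point is the article~\cite{Hillion}. In order to select a $W_1$-geodesic $(f_t)$ on a graph, Hillion orients the edges along the optimal transport, and requires that
\begin{equation}\label{eq:Hillion}
\frac{\partial f_t}{\partial t}=-\nabla g_t \ , \quad \frac{\partial g_t}{\partial t}=-\nabla h_t \ , \quad f_t(x_1)h_t(x_0x_1x_2)=g_t(x_0x_1)g_t(x_1x_2).
\end{equation}
He shows that these curves are critical for the action $\int\sum f\,v\log v$, where $v=g/f$. We keep the orientation, the action and the last equation of~\eqref{eq:Hillion}, but we remove the time: $f$ is the fixed measure $\mu$, and the divergence of $g$ is prescribed. We then expand the square of this divergence over the faces of the cube.

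\medskip

Such an expansion is the Bochner method of~\cite{BCDP}; see~\cite{LeakeLi} for a recent extension. Related computations along curves of measures appear in~\cite{HillionEntropy} and~\cite{RapaportSamson}. The Bochner method is usually applied to a gradient, whose values around a face satisfy an additive relation. The Benamou-Brenier relation is multiplicative, and this is what produces the matrix $T$ without any error term.

\begin{itemize}
\item In Section~\ref{sec:Flows} we construct the flows and prove an energy estimate, Theorem~\ref{th:Energy}.
\item In Section~\ref{sec:Poincare} we deduce Theorems~\ref{th:Directed} and~\ref{th:BL} by duality.
\item Section~\ref{sec:Ising} is devoted to Ising measures. We prove Theorem~\ref{th:DM}, and then consider strong fields and couplings of arbitrary signs.
\end{itemize}

\section{The stationary Benamou-Brenier condition}\label{sec:Flows}

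We write $x\sim y$ when $x$ and $y$ differ in exactly one coordinate. A \emph{flow} is a non-negative function $g$ on the ordered pairs $(x,y)$ with $x\sim y$. It is \emph{upward} if $g(y,x)=0$ whenever $x\rightarrow y$. Its mass and its divergence are
\begin{equation*}
|g|:=\sum_{(x,y)}g(x,y) \ , \qquad \nabla g(x):=\sum_{y\sim x}\big(g(x,y)-g(y,x)\big).
\end{equation*}
Every function $\psi$ on $\Omega$ satisfies
\begin{equation}\label{eq:IPP}
\sum_x\psi(x)\nabla g(x)=\sum_{(x,y)}g(x,y)\big(\psi(x)-\psi(y)\big).
\end{equation}

\subsection{Flows of minimal mass}

Let $r:\Omega\rightarrow\mathbb{R}$ be such that $\sum_xr(x)=0$. As the cube is connected, there are flows with divergence $r$. We denote by $\cG(r)$ the non-empty compact set of those having minimal mass. This mass is the $W_1$-distance between the positive and negative parts of $r$, and the following lemma contains what we need from the $W_1$-orientation of~\cite{Hillion}.

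\begin{lem}\label{lem:Orient}
Let $g\in\cG(r)$.
\begin{enumerate}
\item We have $g(x,y)g(y,x)=0$ whenever $x\sim y$.
\item If $\sum_xr(x)\psi(x)\leq0$ for every increasing function $\psi$, then $g$ is upward.
\end{enumerate}
\end{lem}

\begin{proof}
If $g(x,y)$ and $g(y,x)$ were both positive, subtracting their minimum from each would lower the mass and preserve the divergence. This proves the first point.

\medskip

The functions $1_{\{x\}}-1_{\{y\}}$, for $x\rightarrow y$, generate a closed convex cone whose polar is the set of increasing functions. By Farkas' lemma, the assumption of the second point thus gives an upward flow $g_0$ with $\nabla g_0=r$. Let $N(x)$ be the number of coordinates of $x$ equal to $1$. By~\eqref{eq:IPP}, any flow $\tilde g$ with divergence $r$ satisfies
\begin{equation*}
|\tilde g|=-\sum_xN(x)r(x)+2\sum_{x\rightarrow y}\tilde g(y,x).
\end{equation*}
The last sum vanishes for $g_0$. Since $|g|\leq|g_0|$, it vanishes for $g$.
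\end{proof}

\subsection{Definition of $W_{1,+}$-flows}

\begin{defi}
A $W_{1,+}$-flow with divergence $r$ is a minimizer over $\cG(r)$ of the functional
\begin{equation}
\cI(g):=\sum_{(x,y)}g(x,y)\log\frac{g(x,y)}{\mu(x)},
\end{equation}
where $0\log0=0$. To such a flow we associate the function $h$, defined for $x\sim y\sim z$ with $z\neq x$ by the Benamou-Brenier equation
\begin{equation}\label{eq:BB}
\mu(y)h(x,y,z)=g(x,y)g(y,z).
\end{equation}
\end{defi}

A minimizer exists because $\cI$ is continuous. Its main property is that $h$ only depends on the endpoints of the path:

\begin{prop}\label{prop:Sym}
Let $g$ be a $W_{1,+}$-flow. If $x$ and $z$ are at distance $2$, with common neighbours $y$ and $y'$, then $h(x,y,z)=h(x,y',z)$.
\end{prop}

\begin{proof}
Suppose for instance that $h(x,y,z)>h(x,y',z)$. Then $g(x,y)$ and $g(y,z)$ are positive. For small $s>0$, let $g_s$ be obtained from $g$ by subtracting $s$ on $(x,y)$ and $(y,z)$, and adding $s$ on $(x,y')$ and $(y',z)$. This flow has the same divergence and the same mass as $g$, so $g_s\in\cG(r)$. Moreover,
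\begin{equation*}
\frac{d}{ds}\cI(g_s)=\log\frac{(g(x,y')+s)(g(y',z)+s)}{\mu(y')}-\log\frac{(g(x,y)-s)(g(y,z)-s)}{\mu(y)},
\end{equation*}
which is negative for all small $s>0$. This contradicts the minimality of $\cI(g)$.
\end{proof}

\subsection{The energy estimate}

Let $G_i(x)$ be the net flux through the edge of direction $i$ containing $x$, counted positively upwards. In other words, if $x^-\rightarrow x^+$ is this edge, then $G_i(x):=g(x^-,x^+)-g(x^+,x^-)$. The net flux leaving $x$ along this edge is $-x_iG_i(x)$, so
\begin{equation}\label{eq:divG}
\nabla g(x)=-\sum_{i=1}^nx_iG_i(x).
\end{equation}
A \emph{face} $Q$ of directions $i\neq j$ is a set of four points obtained by fixing all the other coordinates. The functions $J_{ij}$ and $T_{ij}$ are constant on $Q$. For $w\in Q$ we set
\begin{equation*}
q_Q(w):=\frac{w_iG_i(w)\cdot w_jG_j(w)}{\mu(w)}.
\end{equation*}

\begin{lem}\label{lem:Face}
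Let $g$ be a $W_{1,+}$-flow. For every face $Q$ of directions $i,j$, we have
\begin{equation}\label{eq:Face}
\sum_{w\in Q}(1+T_{ij}w_iw_j)\,q_Q(w)\geq0.
\end{equation}
\end{lem}

\begin{proof}
Write $q=q_Q$. Since $|T_{ij}|<1$, the inequality is clear if $q\geq0$ on $Q$. Otherwise $q(y)<0$ for some $y\in Q$, which means that the flow enters $y$ by one edge of $Q$ and leaves it by the other one. We can thus write $Q=\{x,y,y',z\}$, with $g(x,y)>0$ and $g(y,z)>0$.

\medskip

By Proposition~\ref{prop:Sym}, we have $\eta:=h(x,y,z)=h(x,y',z)>0$, so $g(x,y')$ and $g(y',z)$ are positive too. By Lemma~\ref{lem:Orient}, the flow vanishes on the four reversed edges. Hence
\begin{equation}\label{eq:qvalues}
q(y)=q(y')=-\eta \ , \quad q(x)=\frac{g(x,y)g(x,y')}{\mu(x)} \ , \quad q(z)=\frac{g(y,z)g(y',z)}{\mu(z)}.
\end{equation}
Let $\sigma:=x_ix_j$. Then $z_iz_j=\sigma$ and $y_iy_j=y'_iy'_j=-\sigma$. Equations~\eqref{eq:BB} and~\eqref{eq:defT} give
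\begin{equation}\label{eq:qproduct}
q(x)q(z)=\eta^2\,\frac{\mu(y)\mu(y')}{\mu(x)\mu(z)}=\eta^2e^{-4\sigma J_{ij}}=\eta^2\left(\frac{1-\sigma T_{ij}}{1+\sigma T_{ij}}\right)^2 .
\end{equation}
The left-hand side of~\eqref{eq:Face} is therefore
\begin{equation*}
(1+\sigma T_{ij})\big(q(x)+q(z)\big)-2(1-\sigma T_{ij})\eta=(1+\sigma T_{ij})\left(\sqrt{q(x)}-\sqrt{q(z)}\right)^2,
\end{equation*}
which is non-negative.
\end{proof}

\begin{thm}\label{th:Energy}
Every $W_{1,+}$-flow with divergence $r$ satisfies
\begin{equation}\label{eq:Energy}
\sum_x\frac{\langle G(x),(I-T(x))G(x)\rangle}{\mu(x)}\leq\sum_x\frac{r(x)^2}{\mu(x)}.
\end{equation}
\end{thm}

\begin{proof}
A point and an unordered pair of directions determine exactly one face. Squaring~\eqref{eq:divG}, we obtain
\begin{equation}\label{eq:Expand}
\sum_x\frac{r(x)^2}{\mu(x)}=\sum_x\frac{|G(x)|^2}{\mu(x)}+2\sum_Q\sum_{w\in Q}q_Q(w).
\end{equation}
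In the same way, denoting by $i,j$ the directions of $Q$,
\begin{equation*}
\sum_x\frac{\langle G(x),T(x)G(x)\rangle}{\mu(x)}=2\sum_Q\sum_{w\in Q}T_{ij}w_iw_j\,q_Q(w).
\end{equation*}
It remains to add these two identities and to apply Lemma~\ref{lem:Face} to each face.
\end{proof}

\section{Poincar\'e inequalities}\label{sec:Poincare}

In this section, $\langle\cdot,\cdot\rangle_\mu$ and $\|\cdot\|_\mu$ denote the scalar product and the norm of $L^2(\mu)$.

\subsection{The directed inequality}

Each edge has two endpoints, so an upward flow satisfies
\begin{equation}\label{eq:EnergyEdges}
\sum_x\frac{|G(x)|^2}{\mu(x)}=\sum_{x\rightarrow y}\frac{g(x,y)^2}{c(x,y)}.
\end{equation}
We isolate the duality argument, since it will be used twice.

\begin{prop}\label{prop:Duality}
Let $\gamma>0$. Suppose that every upward $W_{1,+}$-flow $g$ satisfies
\begin{equation}\label{eq:Hyp}
\gamma\sum_{x\rightarrow y}\frac{g(x,y)^2}{c(x,y)}\leq\sum_x\frac{(\nabla g(x))^2}{\mu(x)}.
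\end{equation}
Then $\cE^-(f)\geq\gamma\dist(f)^2$ for every $f$, and $\delta(S)\geq\gamma\,\ve(S)/(2n)$ for every $S$.
\end{prop}

\begin{proof}
Let $\bar f$ be the projection of $f$ on the closed convex cone of increasing functions, and let $u:=f-\bar f$. Then $\langle u,\bar f\rangle_\mu=0$, and $\langle u,\psi\rangle_\mu\leq0$ for every increasing $\psi$. Taking $\psi=\pm1$ shows that $u$ has mean zero.

\medskip

Let $g$ be a $W_{1,+}$-flow with divergence $r:=u\mu$. It is upward, by Lemma~\ref{lem:Orient}. Using~\eqref{eq:IPP}, the sign of $g$, the Cauchy-Schwarz inequality and~\eqref{eq:Hyp}, we get
\begin{eqnarray*}
\|u\|_\mu^2 \ = \ \langle u,f\rangle_\mu &=& \sum_{x\rightarrow y}g(x,y)(f(x)-f(y)) \\
&\leq& \sum_{x\rightarrow y}g(x,y)(f(x)-f(y))_+ \ \leq \ \gamma^{-1/2}\,\|u\|_\mu\,\cE^-(f)^{1/2}.
\end{eqnarray*}
As $\|u\|_\mu=\dist(f)$, this is the first inequality.

\medskip

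Now take $f=1_S$. Truncating an increasing function to $[0,1]$ keeps it increasing and does not move it away from $f$, so $0\leq\bar f\leq1$. The sets $\{\bar f>t\}$ are increasing, hence
\begin{equation*}
\ve(S)\leq\int_0^1\mu\big(S\triangle\{\bar f>t\}\big)\,dt=\sum_x\mu(x)|u(x)|.
\end{equation*}
The function $u$ has mean zero, is non-negative on $S$ and is non-positive outside $S$. The last sum thus equals $2\langle u,f\rangle_\mu=2\dist(f)^2$. Finally, $c(x,y)\leq\mu(x)$ gives $\cE^-(f)\leq n\delta(S)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:Directed}]
We may suppose that $\kappa_+<1$. For an upward flow the vectors $G(x)$ have non-negative components, so $\langle G(x),T(x)G(x)\rangle\leq\kappa_+|G(x)|^2$. Theorem~\ref{th:Energy} and equation~\eqref{eq:EnergyEdges} then give~\eqref{eq:Hyp} with $\gamma=1-\kappa_+$.
\end{proof}

\begin{remark}
For the uniform measure we have $\kappa_+=0$ and $\cE^-(1_S)=n\delta(S)/2$, so the proof gives back the inequality of~\cite{GGLRS} with its constant. In general, $O(n/((1-\kappa_+)\ve))$ independent edge tests reject, with probability $2/3$, any set with $\ve(S)\geq\ve$. They never reject an increasing set, and they only use samples of $\mu$ and queries to $S$.
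\end{remark}

\subsection{The Brascamp-Lieb inequality}

\begin{proof}[Proof of Theorem~\ref{th:BL}]
If $x\rightarrow y$ is an edge of direction $i$, then
\begin{equation*}
D_if(x)=\frac{\mu(y)}{\mu(x)+\mu(y)}\big(f(y)-f(x)\big) \ , \qquad D_if(y)=\frac{\mu(x)}{\mu(x)+\mu(y)}\big(f(y)-f(x)\big).
\end{equation*}
Consequently $D_if(x)+D_if(y)=f(y)-f(x)$, and $\sum_x\mu(x)|Df(x)|^2=\cE(f)$. This identity proves the second inequality of~\eqref{eq:BL}, because $I-T(x)\geq(1-\kappa)I$.

\medskip

For the first one, suppose that $f$ has mean zero, and let $g$ be a $W_{1,+}$-flow with divergence $r:=f\mu$. By~\eqref{eq:IPP} we have $\|f\|_\mu^2=-\sum_x\langle G(x),Df(x)\rangle$. The matrices $I-T(x)$ being positive definite, the Cauchy-Schwarz inequality gives
\begin{equation*}
\|f\|_\mu^4\leq\left(\sum_x\frac{\langle G(x),(I-T(x))G(x)\rangle}{\mu(x)}\right)\left(\sum_x\mu(x)\big\langle Df(x),(I-T(x))^{-1}Df(x)\big\rangle\right).
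\end{equation*}
By Theorem~\ref{th:Energy}, the first factor is at most $\|f\|_\mu^2$.
\end{proof}

\begin{remark}
The constants $1-\kappa$ and $1-\kappa_+$ in the two Poincar\'e inequalities are optimal. Take $n=2$, zero field, $\tanh J_{12}=\theta\in[0,1)$ and $f(x)=-x_1-x_2$. Then $\kappa=\kappa_+=\theta$. The function $f$ is centered and $\langle f,\psi\rangle_\mu\leq0$ for increasing $\psi$, so $\dist(f)^2=\Var_\mu(f)=2(1+\theta)$. On the other hand, $\cE^-(f)=\cE(f)=2(1-\theta^2)$.
\end{remark}

\section{Ising measures}\label{sec:Ising}

\subsection{The question of Ding and Mossel}

We will use the FKG inequality~\cite{FKG}: under a ferromagnetic Ising measure, two increasing events are non-negatively correlated, and so are two decreasing events.

\begin{proof}[Proof of Theorem~\ref{th:DM}]
The first point is a particular case of Theorem~\ref{th:Directed}.

\medskip

For the second point, set $L:=\cosh^2K$. Let $\mu'$ be the Ising measure with the same field as $\mu$ and with couplings defined by $\tanh J'_{ij}=(1-1/n)T_{ij}$. By the mean value theorem, $0\leq J_{ij}-J'_{ij}\leq LT_{ij}/n$. Testing $T$ on a constant vector gives $\sum_{i<j}T_{ij}\leq n\kappa/2\leq n/2$. The exponents in~\eqref{eq:Ising} for $\mu$ and $\mu'$ thus differ by at most $L/2$, and $e^{-L}\leq\mu/\mu'\leq e^L$. The first point applies to $\mu'$, for which $\lmax(\tanh J')\leq1-1/n$. With obvious notation,
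\begin{equation*}
\delta(S)\geq e^{-L}\delta'(S)\geq\frac{e^{-L}}{2n^2}\,\ve'(S)\geq\frac{e^{-2L}}{2n^2}\,\ve(S).
\end{equation*}
The sets $\emptyset$ and $\Omega$ are increasing, so $\ve(S)\leq1/2$. Since $e^2<8$, the right-hand side is at least $2^{-1-3L}(\ve(S)/n)^2\geq(\ve(S)/n)^{3+3L}$.

\medskip

We turn to the third point. If $b\leq1$, then $\kappa=d\tanh(b/d)\leq1$ and the second point applies with $K=1$. For $b>1$ we extend the Curie-Weiss example of~\cite{DingMossel}. Here $\mu(x)=Z^{-1}\exp(\frac{b}{2d}\langle x,Wx\rangle)$. Jensen's inequality, applied to the product measure whose coordinates have mean $m$, gives
\begin{equation*}
\frac1n\log Z\geq\frac{bm^2}{2}-\frac{1+m}{2}\log\frac{1+m}{2}-\frac{1-m}{2}\log\frac{1-m}{2}=\log2+\frac{b-1}{2}m^2+O(m^4).
\end{equation*}
Choosing $m$ small, we get $Z\geq2^ne^{\alpha n}$ for some $\alpha>0$ depending only on $b$. Let $M(x):=\sum_ix_i$. The assumption on the second eigenvalue gives $\langle x,Wx\rangle\leq dM(x)^2/n+o(dn)$ uniformly in $x$, so
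\begin{equation*}
\mu(|M|\leq2)\leq e^{-\alpha n+o(n)}.
\end{equation*}
Take $S:=\{M<0\}$. An edge $x\rightarrow y$ leaving $S$ starts in $\{|M|\leq2\}$, so $\delta(S)\leq e^{-\alpha n+o(n)}$. By symmetry, $\mu(S)\rightarrow1/2$. As $S$ is decreasing, the FKG inequality shows that every increasing set $A$ satisfies
\begin{equation*}
\mu(S\triangle A)=\mu(S\cap A^c)+\mu(S^c\cap A)\geq\mu(S)\mu(A^c)+\mu(S^c)\mu(A)\geq\min(\mu(S),\mu(S^c)).
\end{equation*}
Thus $\ve(S)\rightarrow1/2$, and~\eqref{eq:DM} fails for every fixed $a$ when $n$ is large.
\end{proof}

At low temperature, the inequality is restored by a strong enough field:

\begin{prop}\label{prop:Field}
Let $\mu$ be a ferromagnetic Ising measure, and let $\Lambda$ be the largest eigenvalue of the matrix $(e^{4J_{ij}}-1)_{i,j}$. Suppose that each coordinate, conditionally on any values of the others, equals $-1$ with probability at most $p$. Then~\eqref{eq:Directed} holds with $p\Lambda$ in place of $\kappa_+$.
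\end{prop}

\begin{proof}
We may suppose that $p\Lambda<1$. Let $g$ be an upward $W_{1,+}$-flow, and let $Q$ be a face of directions $i,j$, with lowest point $x$ and highest point $z$. By Proposition~\ref{prop:Sym}, equations~\eqref{eq:qvalues} and~\eqref{eq:qproduct} hold with $\sigma=1$ and some $\eta\geq0$. Hence $2\eta\leq q_Q(x)+e^{4J_{ij}}q_Q(z)$, which gives $\sum_{w\in Q}q_Q(w)\geq-(e^{4J_{ij}}-1)q_Q(z)$. Grouping the faces according to their highest point, we obtain
\begin{equation*}
2\sum_Q\sum_{w\in Q}q_Q(w)\geq-\sum_z\frac{\Lambda}{\mu(z)}\sum_{i\,:\,z_i=1}G_i(z)^2=-\Lambda\sum_{y\rightarrow z}\frac{g(y,z)^2}{\mu(z)}.
\end{equation*}
For $y\rightarrow z$ we have $c(y,z)/\mu(z)=\mu(y)/(\mu(y)+\mu(z))\leq p$. Equations~\eqref{eq:Expand} and~\eqref{eq:EnergyEdges} now give~\eqref{eq:Hyp} with $\gamma=1-p\Lambda$, and Proposition~\ref{prop:Duality} applies.
\end{proof}

\subsection{Couplings of arbitrary signs}\label{sec:Signs}

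Negative couplings are never an obstacle to the directed inequality.

\begin{prop}
If $\mu(x\vee y)\mu(x\wedge y)\leq\mu(x)\mu(y)$ for all $x,y$, then $\delta(S)\geq\ve(S)/(2n)$ for every $S$. This inequality holds in particular for antiferromagnetic Ising measures at every temperature, and it extends to the hard-core model at every fugacity.
\end{prop}

\begin{proof}
All the entries of $T(x)$ are non-positive, so $\kappa_+=0$. A hard-core measure is a limit of antiferromagnetic Ising measures with fields, and $\delta(S)$ and $\ve(S)$ depend continuously on $\mu$.
\end{proof}

The edge test may thus be efficient even when the Glauber dynamics mixes slowly. We now compare $\kappa$ with the spectrum of $J$.

\begin{lem}\label{lem:Compare}
Let $J$ be a symmetric matrix with zero diagonal, whose extreme eigenvalues are $-\lambda_-\leq0\leq\lambda_+$. Then
\begin{equation*}
\|\tanh J-J\|\leq\frac13\max_i\sum_j|J_{ij}|^3\leq\frac13\lambda_+^2\lambda_-.
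\end{equation*}
\end{lem}

\begin{proof}
The norm of a symmetric matrix is at most its largest absolute row sum, and $|\tanh t-t|\leq|t|^3/3$. This gives the first inequality. The matrix $(\lambda_+I-J)(\lambda_-I+J)$ is positive semi-definite, and its diagonal shows that $\sum_jJ_{ij}^2\leq\lambda_+\lambda_-$. Testing $J$ on vectors supported on $\{i,j\}$ shows that $|J_{ij}|\leq\lambda_+$.
\end{proof}

Here are some consequences.

\begin{itemize}
\item If $\lambda_++\lambda_-<1$, then $\kappa\leq\lambda_++\lambda_-/3$. Theorem~\ref{th:BL} thus improves the spectral gap $1-\lambda_+-\lambda_-$ of~\cite{EKZ}. It also contains the bound of~\cite{Hayes} and~\cite{Wu}, because $\kappa\leq\lmax(\tanh|J|)$.
\item For a general measure with $\|J(x)\|\leq\theta$ for every $x$, the spectral gap is at least $1-\theta-\theta^3/3$. The small constant of~\cite{AJKPV} can therefore be taken equal to $0.8$ as far as the gap is concerned.
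\item For the antiferromagnet $J=-\beta W$ on a graph with adjacency matrix $W$, we have $\kappa=|\lambda_{\min}(W)|\tanh\beta$. On a random $\Delta$-regular graph, $|\lambda_{\min}(W)|\leq2\sqrt{\Delta-1}+o(1)$ with high probability, by~\cite{Friedman}. The gap is then bounded below, for all fields, as soon as $2\sqrt{\Delta-1}\tanh\beta<1$. This model is treated by another method in~\cite{AKV}.
\item In the Sherrington-Kirkpatrick model, the $J_{ij}$ are independent centered Gaussian variables with variance $\beta^2/n$. The maximum of $\langle v,Jv\rangle$ over non-negative unit vectors converges in probability to $\sqrt2\,\beta$, see~\cite{MontanariRichard}, and $\|T-J\|\rightarrow0$ by Lemma~\ref{lem:Compare}. The directed inequalities~\eqref{eq:Directed} thus hold with a positive constant for $\beta<1/\sqrt2$. Theorem~\ref{th:BL} gives a spectral gap for $\beta<1/2$. To our knowledge this last range has already been reached in 2026 by a Bochner-type argument of S.~Wang, and we do not claim it as new.
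\end{itemize}

\begin{remark}\label{rk:open}
Consider the ferromagnets with a constant coupling $\beta$ on graphs of maximal degree $\Delta\geq3$. By Theorem~\ref{th:DM}, they all satisfy~\eqref{eq:DM} when $\tanh\beta\leq1/\Delta$. When $\tanh\beta>1/(\Delta-1)$, the configurations with magnetization close to zero have exponentially small mass on a random $\Delta$-regular graph, see~\cite{DemboMontanari}, so the set $\{M<0\}$ violates~\eqref{eq:DM}. We have not decided the range
\begin{equation*}
\frac1\Delta<\tanh\beta\leq\frac1{\Delta-1}.
\end{equation*}

It is also natural to ask whether the directed Talagrand inequality of~\cite{KMS} holds when $\kappa_+<1$. Theorem~\ref{th:Energy} bounds the mean square of the velocity $|G(x)|/\mu(x)$, whereas such an inequality would call for a pointwise bound.
\end{remark}

\end{document}
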